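\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
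\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{im}

\title{Independence of $\ell$ for the Intersection Form of Singular Projective Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a projective variety of even dimension $n$, with arbitrary singularities, over an algebraically closed field of characteristic $p>0$. We prove that a single quadratic form over $\Q$ induces the intersection form on $\IH^n(X,\Ql)$ for every prime $\ell\ne p$. This refines Gabber's theorem that the dimension of this space is independent of $\ell$. The proof writes $X$ as the quotient of a generic double cover and recovers the form from the anti-invariant cohomology, which has large monodromy.

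As an application, we obtain the same result for the Lefschetz forms in all even degrees and for the invariants of arbitrary finite group actions, and we show that the determinant of the space of Tate classes is independent of $\ell$. We also prove a version for determinants with coefficients in a compatible family of sheaves.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}
The intersection form is the basic quadratic invariant of a projective variety $X$ of even dimension $n$. For singular complex varieties, Goresky and MacPherson \cite{GM} constructed it on the intersection cohomology $\IH^n(X,\Q)$, and Siegel \cite{Siegel} showed that its class in the Witt ring $W(\Q)$ is a bordism invariant refining the signature. Now let $k$ be an algebraically closed field of characteristic $p>0$ and let $X$ be defined over $k$. The theory of perverse sheaves \cite{BBD} then provides one quadratic space $\IH^n(X,\Ql)$ for each prime $\ell\ne p$.

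No cohomology theory with rational coefficients underlies these spaces, as Serre's example of a supersingular elliptic curve shows. Nevertheless, Gabber proved that they all have the same dimension, see \cite{Fujiwara}. This leaves open whether their isometry classes are independent of $\ell$, that is, whether they all come from one quadratic space over $\Q$. By weak approximation, this is automatic for any finite set of primes, so the question concerns all $\ell$ at once.

If $X$ is smooth and lifts to characteristic zero, singular cohomology gives a positive answer. For singular $X$, there is no formula in terms of Betti numbers to aim for: the cone over a rational normal curve of degree $e$ has intersection form $\langle e\rangle$. One can embed intersection cohomology into the cohomology of a smooth alteration, but the image is not known to be cut out by an algebraic correspondence.

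\subsection*{Independence of $\ell$ and the Generic Double Cover}
\addcontentsline{toc}{subsection}{Independence of $\ell$ and the Generic Double Cover}
Let $(V_\ell)_{\ell\ne p}$ be a family of quadratic spaces, with $V_\ell$ over $\Ql$. We say that the family is \emph{defined over $\Q$} if there is a quadratic space $V$ over $\Q$ with $V\otimes\Ql\cong V_\ell$ for all $\ell\ne p$. We say that it has \emph{rational determinant} if one element of $\Q^\times$ represents $\det V_\ell\in\Ql^\times/\Ql^{\times2}$ for all $\ell\ne p$. Our main result answers the question above for all projective varieties, including the cases $p=2$ and $\ell=2$.

\begin{theorem*}[see Theorem \ref{thm:main}]
Let $X$ be a projective variety of even dimension $n$ over $k$. Then the family $(\IH^n(X,\Ql))_{\ell\ne p}$ is defined over $\Q$.
\end{theorem*}

On the way we prove the following statement, in which the coefficients are not assumed to be of geometric origin and may be wildly ramified.

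\begin{theorem*}[see Theorem \ref{thm:det}]
Let $X$ be an irreducible, projective variety of dimension $n\ge1$ over $k$. Let $(\cL_\ell)$ be a compatible family of absolutely irreducible lisse sheaves with $(-1)^n$-symmetric perfect pairings on a dense, smooth, open subset of $X$. If $\IH^n(X,\cL_\ell)$ has even dimension, then this family of quadratic spaces has rational determinant.
\end{theorem*}

The starting point is that an isometry $F$ without the eigenvalues $\pm1$ determines the determinant of a quadratic space: it is $\det(F-F^{-1})$. One would like to take for $F$ a Frobenius, whose characteristic polynomial is independent of $\ell$. This fails on $\IH^n(X,\Ql)$ because of the Tate classes, so we move to a space with no such classes.

Let $D\to X$ be a generic double cover and let $V$ be the anti-invariant part of $\IH^n(D,\Ql)$. Write $w(X)$ for the Witt class of the intersection form. Since $X$ is the quotient of $D$ by an involution, we have
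\[
  w(D)=\langle2\rangle\cdot w(X)+[V].
\]
On the other hand, $D$ degenerates to two copies of $X$. In Section~\ref{sec:sections}, we deduce from this that $w(D)=2w(X)-w(X')$ for a variety $X'$ of dimension $n-2$. The class $w(X)$ does not cancel from these two equations, because $2-\langle2\rangle=\langle2\rangle$ is a unit in the Witt ring. Hence $V$ and $X'$ determine $w(X)$. In Section~\ref{sec:double}, we show that the monodromy group of $V$, as the double cover varies, contains the special orthogonal group. This supplies the Frobenius elements and the lattices that we need in Section~\ref{sec:independence}.

The rational form that we obtain is not canonical. We make no statement about the prime $\ell=p$ or about proper varieties that are not projective.

\subsection*{Application: Lefschetz Forms, Quotients and Tate Classes}
\addcontentsline{toc}{subsection}{Application: Lefschetz Forms, Quotients and Tate Classes}
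Since singularities are allowed, we may apply the main theorem to cones and to quotients. In Section~\ref{sec:applications}, this gives the following results, which are of interest for smooth varieties as well.

\begin{corollary*}[see Corollaries \ref{cor:lefschetz} and \ref{cor:tate}]
Let $X$ be a projective variety of dimension $n$ over $k$, let $L$ be an ample line bundle and let $0\le 2j\le n$. Then the spaces $\IH^{2j}(X,\Ql)$ with the forms $(x,y)\mapsto\int c_1(L)^{n-2j}xy$ are defined over $\Q$. If $k=\overline\F_p$, then their subspaces of generalised Tate classes have rational determinant.
\end{corollary*}

For smooth $X$, the last assertion is predicted by the strong form of the Tate conjecture, according to which these subspaces come from algebraic cycles modulo numerical equivalence.

\begin{corollary*}[see Corollary \ref{cor:quotient}]
Let a finite group $G$, whose order may be divisible by $p$, act on a connected, smooth, projective variety $Y$ of even dimension $n$ over $k$. Then the spaces $H^n(Y,\Ql)^G$ with the cup product are defined over $\Q$.
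\end{corollary*}

\subsection*{Related Work}
\addcontentsline{toc}{subsection}{Related Work}
The closest earlier result is Gabber's theorem \cite{Fujiwara}, which we use. Sun and Zheng \cite{SZ} use the symmetry of the pairing on intersection cohomology to prove parity results. For smooth varieties, Ogus \cite{Ogus} studies the discriminant of the cup product, mainly in crystalline cohomology, and Ancona \cite{Ancona} uses $\ell$-adic isometry classes, obtained from a lift, to compute the signature on algebraic cycles. We know of no earlier comparison of the isometry classes for varying $\ell$ that applies to arbitrary singular varieties.

Several ideas in the proof come from elsewhere. Witt classes of self-dual complexes appear in the work of Cappell and Shaneson \cite{CS}. Proposition~\ref{prop:quadric} is an analogue of Hirzebruch's functional equation for the virtual signature \cite{Hirzebruch}, and we prove it with a double point degeneration in the sense of Levine and Pandharipande \cite{LP}. Lemma~\ref{lem:quotient} computes the form of a quotient from the invariants and the factor $\langle|G|\rangle$, as Br\"oring \cite{Broering} does for the Hodge cohomology of smooth, tame quotients. The computation of monodromy from moments and Larsen's alternative follows Katz \cite{Katz}. Lemma~\ref{lem:isometry} is classical, compare Zassenhaus \cite{Zassenhaus}, and Zywina \cite{Zywina} uses it to find discriminants in families of quadratic twists of elliptic curves.

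\subsection*{Notation and Conventions}
\addcontentsline{toc}{subsection}{Notation and Conventions}
The field $k$ is algebraically closed of characteristic $p>0$, and $\ell$ always denotes a prime different from $p$. A \emph{variety} is a reduced, separated, equidimensional scheme of finite type, possibly empty. Intersections and preimages of varieties carry the reduced structure. We write $\omega_X$ for the $\ell$-adic dualising complex of $X$. We fix a generator of $\Z_\ell(1)$ over $k$ and omit Tate twists unless a Galois action is involved.

A \emph{generic} member of a parameter space is its geometric generic point. When we choose one, we extend $k$ accordingly. This changes neither cohomology groups nor pairings, and the choice does not depend on $\ell$.

A \emph{quadratic space} is a finite-dimensional vector space with a non-degenerate symmetric bilinear form. We write $\langle a\rangle$ for the form $(x,y)\mapsto axy$ and $W(F)$ for the Witt ring of a field $F$. A quadratic space over $\Ql$ is \emph{unimodular} if it contains a self-dual $\Z_\ell$-lattice. For odd $\ell$, this only depends on the Witt class, and the unimodular classes form a subring of $W(\Ql)$.

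\section{The Intersection Form and Its Witt Class}
\label{sec:form}

\subsection{Construction and Properties}

\begin{definition}
A \emph{coefficient system} of sign $\varepsilon\in\{\pm1\}$ on an $n$-dimensional variety $X$ is a lisse $\Ql$-sheaf $\cL$ on a dense, smooth, open subset $j\colon X^\circ\to X$, together with an $\varepsilon$-symmetric perfect pairing. We write
\[
  \IC_X(\cL)=j_{!*}(\cL[n])\quad\text{and}\quad \IH^i(X,\cL)=H^{i-n}(X,\IC_X(\cL)).
\]
Pullbacks of $\cL$ are again denoted by $\cL$. If $\cL$ is omitted, it is the constant sheaf with the pairing $\langle1\rangle$.
\end{definition}

The functor $j_{!*}$ is fully faithful and commutes with Verdier duality. Hence the pairing on $\cL$ extends uniquely to a perfect pairing $\IC_X(\cL)\otimes\IC_X(\cL)\to\omega_X$. We normalise it so that over $X^\circ$ it induces the cup product followed by the trace in middle degree. It is symmetric if $\varepsilon=(-1)^n$.

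\begin{definition}
Let $P$ be a perverse sheaf on a projective $k$-scheme $T$ with a symmetric perfect pairing $P\otimes P\to\omega_T$. We write $w(P)\in W(\Ql)$ for the class of the quadratic space $H^0(T,P)$. If $X$ is projective and $\cL$ has sign $(-1)^n$, we call the resulting form on $\IH^n(X,\cL)$ the \emph{intersection form}, and we write $w(X,\cL)=w(\IC_X(\cL))$.
\end{definition}

\begin{rem}
\label{rem:generic}
A pairing on an intersection complex is determined by its restriction to a dense, open subset of the support. If the supports of two intersection complexes have no irreducible component in common, then every pairing between them is zero. Both facts hold because an intersection complex has no non-zero subobject or quotient with nowhere dense support.
\end{rem}

\begin{lemma}
\label{lem:isotropic}
Let $P$ be as above and let $I\subset P$ be a perverse subsheaf with $I\subset I^\perp$. Then $w(P)=w(I^\perp/I)$.
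\end{lemma}

\begin{proof}
First assume that $I=I^\perp$. Then $P/I$ is the Verdier dual of $I$, so we get an exact sequence
\[
  H^0(T,I)\to H^0(T,P)\to H^0(T,I)^\vee
\]
in which the second map is the transpose of the first. The image of $H^0(T,I)$ is therefore its own orthogonal complement, and $w(P)=0$. In general, apply this case to the diagonal embedding of $I^\perp$ into $P\oplus I^\perp/I$, where the pairing on the second summand is negated.
\end{proof}

\begin{lemma}
\label{lem:quotient}
Let $\pi\colon D\to X$ be a finite morphism of $n$-dimensional projective varieties. Assume that $\pi$ is invariant under a finite group $G$ acting on $D$ and is a $G$-torsor over a dense, open subset of $X$. Let $\cL$ be a coefficient system of sign $(-1)^n$ on $X$. Then there is an isometry
\[
  \IH^n(D,\cL)^G\cong\langle|G|\rangle\otimes\IH^n(X,\cL).
\]
\end{lemma}

\begin{proof}
As $\pi$ is finite, $\pi_*$ commutes with intermediate extension. Hence $(\pi_*\IC_D(\cL))^G=\IC_X(\cL)$. Where $\pi$ is a torsor, pullback followed by the trace is multiplication by $|G|$. Thus the two pairings on $\IC_X(\cL)$ differ by this factor on a dense, open subset, and so everywhere by Remark~\ref{rem:generic}.
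\end{proof}

\begin{lemma}
\label{lem:point}
Let $X$ be a projective variety of even dimension $n\ge2$ and let $\pi\colon\hat X\to X$ be the blow-up of a smooth point. Then $\IH^n(\hat X)\cong\IH^n(X)\perp\langle-1\rangle$.
\end{lemma}

\begin{proof}
The complex $\IC_X$ is constant near the point, so $\IC_{\hat X}=\pi^*\IC_X$ and $R\pi_*\IC_{\hat X}=\IC_X\otimes R\pi_*\Ql$. As in the smooth case, $\IH^n(\hat X)$ is thus the direct sum of $\pi^*\IH^n(X)$ and the line spanned by $[E]^{n/2}$, where $E$ is the exceptional divisor. The map $\pi^*$ is an isometry onto its image. This image restricts to zero on $E$ and hence is orthogonal to $[E]^{n/2}$. Finally, $[E]^n$ has degree $(-1)^{n-1}=-1$.
\end{proof}

\subsection{Compatible Families}

\begin{definition}
\label{def:compatible}
A family $(\cL_\ell)_{\ell\ne p}$ of coefficient systems on one open subset $X^\circ\subset X$ is \emph{compatible} if the following holds. There are an integral scheme $S$ of finite type over $\F_p$ whose function field is contained in $k$, a model $\cX^\circ\subset\cX$ of $X^\circ\subset X$ over $S$, and an integer $a$, such that
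\begin{enumerate}
\item each $\cL_\ell$ descends to a lisse sheaf on $\cX^\circ$ that is pure of weight $a$, and its pairing descends to a pairing with values in $\Ql(-a)$, and
\item at each closed point of $\cX^\circ$, the characteristic polynomial of Frobenius on $\cL_\ell$ has rational coefficients and is independent of $\ell$.
\end{enumerate}
\end{definition}

The constant sheaves form a compatible family, and pullbacks of compatible families are compatible.

\begin{theorem}[{Gabber, see \cite[Theorems 1 and 3]{Fujiwara}}]
\label{thm:gabber}
Let $(\cL_\ell)$ be a compatible family for which $S$ is the spectrum of a finite field. Then the trace of Frobenius on the stalk of $\IC_X(\cL_\ell)$, at any point with values in a finite field, is rational and independent of $\ell$. If $X$ is projective, the same holds for the characteristic polynomial of Frobenius on each $\IH^i(X,\cL_\ell)$.
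\end{theorem}

\begin{rem}
\label{rem:spread}
Let $S$ be arbitrary and let $X$ be projective. Intermediate extensions are built from finitely many direct images and truncations \cite[Proposition 2.1.11]{BBD}. By generic base change \cite[Th.\ finitude, Th\'eor\`eme 1.9]{SGA}, there is thus for each $\ell$ a dense, open subset $S_\ell\subset S$ over which
\[
  P_\ell:=\IC_{\cX}(\cL_\ell)[-\dim S]
\]
restricts to the intersection complex of every fibre and has lisse direct images. Specialising to a closed point of $S_\ell\cap S_{\ell'}$ shows that $\dim\IH^i(X,\cL_\ell)$ is independent of $\ell$.
\end{rem}

\subsection{Two Lemmas on Quadratic Spaces}

\begin{lemma}
\label{lem:isometry}
Let $F$ be an isometry of a quadratic space $V$ in characteristic zero, and assume that neither $1$ nor $-1$ is an eigenvalue of $F$. Then $\det V=\det(F-F^{-1})$ modulo squares.
\end{lemma}

\begin{proof}
The map $F-F^{-1}$ is invertible and skew-adjoint. If $B$ is a Gram matrix of $V$, then $B(F-F^{-1})$ is an invertible alternating matrix, so its determinant is a square.
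\end{proof}

\begin{lemma}
\label{lem:descent}
Let $(V_\ell)_{\ell\ne p}$ be quadratic spaces of the same dimension $r$. Assume that the family has rational determinant, that almost all $V_\ell$ are unimodular, and that all $V_\ell$ represent one number $c\in\Q^\times$. Then the family is defined over $\Q$.
\end{lemma}

\begin{proof}
Let $\delta\in\Q^\times$ represent the determinants. For $r=1$ take $\langle c\rangle$, and for $r=2$ take $\langle c\rangle\perp\langle c\delta\rangle$. Let $r\ge3$, and choose a real quadratic space $V_\infty$ of dimension $r$ and determinant $\delta$. Almost all $V_\ell$ have trivial Hasse invariant. Both values of the Hasse invariant occur among the spaces of dimension $r$ and determinant $\delta$ over $\Q_p$, by \cite[Chapter IV, Proposition 6]{Serre}. We can therefore choose such a space $V_p$ for which the product of all Hasse invariants is $1$. By \cite[Chapter IV, Proposition 7]{Serre}, these local spaces come from a space over $\Q$.
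\end{proof}

\section{Results on Generic Sections}
\label{sec:sections}
In this section, $\ell$ is fixed, $Y\subset\PP^N$ is a closed subvariety, and $\cL$ is a coefficient system on $Y^\circ\subset Y$. Our aim is to compute the Witt class of a generic quadric section of $Y$.

\subsection{Transversality}
Let $C\subset T^*\PP^N$ be a closed, conical subset and let $W$ be a smooth variety. A morphism $\rho\colon W\to\PP^N$ is \emph{$C$-transversal} at $z\in W$ if no non-zero covector of $C$ at $\rho(z)$ vanishes on the image of $T_zW$.

\begin{theorem}[{Beilinson \cite{Beilinson}}]
\label{thm:beilinson}
There is a closed, conical subset $C\subset T^*\PP^N$ of dimension at most $N$ with the following property, also after extending $k$. Let $W$ be a smooth variety, and let $\rho\colon W\to\PP^N$ and $f\colon W\to\A^r$ be morphisms. Assume that $f$ is smooth at $z$ and that the restriction of $\rho$ to the fibre of $f$ through $z$ is $C$-transversal at $z$. Then $\rho^*\IC_Y(\cL)$ is locally acyclic relative to $f$ near $z$.
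\end{theorem}

For $C$ one takes the singular support of the reduction modulo $\ell$ of an integral model of $\IC_Y(\cL)$. We fix such a $C$ and enlarge it, if necessary, to contain the conormal bundle of $Y^\circ$. Then every $C$-transversal morphism is transversal to $Y^\circ$.

\begin{lemma}
\label{lem:translate}
Let $\rho_0\colon W\to\PP^N$ be a morphism from a smooth variety, let $\gamma\in\GL_{N+1}$ be generic, and put $\rho=\gamma\circ\rho_0$.
\begin{enumerate}
\item The preimage $\rho^{-1}(Y)$ is a variety of dimension $\dim Y+\dim W-N$ in which $\rho^{-1}(Y^\circ)$ is dense, and
\[
  \rho^*\IC_Y(\cL)[\dim W-N]=\IC_{\rho^{-1}(Y)}(\cL).
\]
\item If $\rho_0$ is a closed immersion, then $\rho$ is $C$-transversal.
\end{enumerate}
\end{lemma}

\begin{proof}
The action map $\GL_{N+1}\times W\to\PP^N$ is smooth. Up to the shift in dimension, intermediate extension commutes with smooth pullback and with restriction to the geometric generic fibre over $\GL_{N+1}$. This proves (1).

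The group $\GL_{N+1}$ acts transitively on $\PP(T^*\PP^N)$, which has dimension $2N-1$. The projectivisations of $C$ and of the conormal bundle of $W$ have dimension at most $N-1$. By Kleiman's theorem \cite[Theorem 2 (i)]{Kleiman}, the first does not meet a generic translate of the second. This proves (2).
\end{proof}

A generic tuple of homogeneous forms can be written as the generic translate of another generic tuple. Lemma~\ref{lem:translate} therefore applies to all the smooth varieties that we construct from such a tuple below.

\subsection{The Witt Class of a Quadric Section}

\begin{proposition}
\label{prop:quadric}
Assume that $Y$ has dimension $n+1$ and that $\cL$ has sign $(-1)^n$. Let $(H_1,H_2,Q)$ be a generic triple consisting of two hyperplanes and a quadric. Then
\[
  w(Y\cap Q,\cL)=2w(Y\cap H_1,\cL)-w(Y\cap H_1\cap H_2\cap Q,\cL)
\]
in $W(\Ql)$.
\end{proposition}

\begin{proof}
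Let $h_1,h_2,g$ be equations of $H_1,H_2,Q$, and put $H=H_1\cap H_2$ and $Z=H\cap Q$. All these intersections are smooth.

\emph{Step 1: the degeneration.}
Let $\cQ$ be the blow-up of $\{h_1h_2=tg\}\subset\PP^N\times\A^1$ in the subscheme $\{h_1=t=0\}$. It comes with a proper morphism $t\colon\cQ\to\A^1$ and a morphism $\rho\colon\cQ\to\PP^N$. Over a standard affine chart of $\PP^N$, it is covered by the two charts
\[
  \{h_1=tz,\ g=zh_2\}\quad\text{and}\quad\{t=h_1v,\ h_2=vg\}.
\]
These equations show that the fibre $\cQ_0$ is reduced and is the union of the blow-up $A$ of $H_1$ in $Z$ and of $B=\{v=0\}\cong H_2$. The intersection $A\cap B$ is $\{h_1=v=0\}\cong H$. The morphism $t$ is smooth along $\cQ_0\setminus H$. Along $H$, it is the composite of the smooth morphism $(h_1,v)$ to $\A^2$ with the multiplication $\A^2\to\A^1$. The geometric generic fibre of $t$ is a generic quadric.

By Lemma~\ref{lem:translate}~(2), the subvarieties $H_1$, $H_2$, $H$ and $Z$ are $C$-transversal. So is $\rho|_A$, since the image of its differential at any point contains a tangent space of $H_1$ or of $Z$.

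\emph{Step 2: nearby cycles.}
Put $P=\rho^*\IC_Y(\cL)[-1]$ and let $\Psi$ be the nearby cycles functor at $t=0$. By Lemma~\ref{lem:translate}~(1), the restriction of $P$ to the generic fibre is the intersection complex of a generic quadric section of $Y$. The functor $\Psi$ preserves perversity and commutes with duality, compatibly with proper direct images \cite[\S4]{Illusie}. Hence $\Psi P$ is a perverse sheaf on $\cQ_0$ with a symmetric perfect pairing that is invariant under inertia, and
\[
  w(\Psi P)=w(Y\cap Q,\cL).
\]

We claim that the natural map
\begin{equation}
\label{eq:nearby}
  P|_{\cQ_0}\otimes\Psi\Ql\to\Psi P
\end{equation}
is an isomorphism. Along $\cQ_0\setminus H$, the complex $P$ is locally acyclic relative to $t$ by Theorem~\ref{thm:beilinson}, so both sides equal $P|_{\cQ_0}$. Along $H$, the same theorem shows that $P$ is locally acyclic relative to $f=(h_1,v)$. The projection formula for locally acyclic complexes \cite[Th.\ finitude, Appendice, Proposition 2.10]{SGA} then identifies both sides with the tensor product of $P|_{\cQ_0}$ and the pullback under $f$ of the nearby cycles of the multiplication $\A^2\to\A^1$. This proves the claim.

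Let $\sigma$ be an element of inertia that maps to a generator of $\Z_\ell(1)$. As $\cQ$ is semistable along $\cQ_0$, the perverse sheaf $\Psi\Ql[N-1]$ has a three-step filtration with graded pieces
\[
  \Q_{\ell,H}[N-2],\qquad \Q_{\ell,A}[N-1]\oplus\Q_{\ell,B}[N-1],\qquad \Q_{\ell,H}[N-2],
\]
and $\sigma-1$ factors through an isomorphism from the top quotient to the bottom subobject, see \cite{RZ} and \cite[\S3]{Illusie}. We tensor the corresponding distinguished triangles with $P|_{\cQ_0}[1-N]$. Put $Y_A=(\rho|_A)^{-1}(Y)$. By Lemma~\ref{lem:translate}~(1), the three pieces become
\[
  \IC_{Y\cap H}(\cL),\qquad \IC_{Y_A}(\cL)\oplus\IC_{Y\cap H_2}(\cL),\qquad \IC_{Y\cap H}(\cL).
\]
These are perverse. By \eqref{eq:nearby}, they are thus the graded pieces of a filtration of $\Psi P$, whose first two steps are $\im(\sigma-1)$ and $\ker(\sigma-1)$.

As $\sigma$ is an isometry, we have $\im(\sigma-1)^\perp=\ker(\sigma-1)$. So Lemma~\ref{lem:isotropic} lets us replace $\Psi P$ by the middle piece. The family $\rho^{-1}(Y^\circ)\to\A^1$ is smooth at the generic points of $Y_A$ and $Y\cap H_2$, so there the pairing on $\Psi P$ is the standard one. Remark~\ref{rem:generic} now gives
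\begin{equation}
\label{eq:components}
  w(Y\cap Q,\cL)=w(Y_A,\cL)+w(Y\cap H_2,\cL).
\end{equation}

\emph{Step 3: the blow-up.}
Let $b\colon A\to H_1$ be the blow-down. Pullback and the Gysin map of the exceptional divisor give $Rb_*\Ql=\Ql\oplus\Q_{\ell,Z}[-2]$. The projection formula and Lemma~\ref{lem:translate}~(1) then yield
\[
  Rb_*\IC_{Y_A}(\cL)=\IC_{Y\cap H_1}(\cL)\oplus\IC_{Y\cap Z}(\cL).
\]
By Remark~\ref{rem:generic}, the summands are orthogonal and we may compute their pairings over $Y^\circ$. There $b$ is the blow-up of a smooth variety in a smooth centre of codimension two. The first summand carries the standard pairing because $b$ is birational. The second carries the negative of the standard pairing, because the normal bundle of the exceptional divisor has degree $-1$ on the fibres. Hence
\[
  w(Y_A,\cL)=w(Y\cap H_1,\cL)-w(Y\cap Z,\cL).
\]
Since $H_1$ and $H_2$ are both generic, we have $w(Y\cap H_2,\cL)=w(Y\cap H_1,\cL)$. Substituting into \eqref{eq:components} finishes the proof.
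\end{proof}

\begin{corollary}
\label{cor:even}
In the situation of Proposition~\ref{prop:quadric}, let $Y_j$ be the intersection of $Y$ with $j$ generic hyperplanes. Then
\[
  w(Y\cap Q,\cL)=2\sum_{i\ge0}(-1)^iw(Y_{2i+1},\cL).
\]
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:quadric} successively to $Y,Y_2,Y_4,\dots$, until the quadric section is empty.
\end{proof}

\section{The Generic Double Cover}
\label{sec:double}
In this section, $X$ is an irreducible, projective variety of dimension $n\ge1$, and $(\cL_\ell)$ is a compatible family of absolutely irreducible coefficient systems of sign $(-1)^n$ on $X$.

\subsection{Construction}
Since $e^{-2\pi^2}<1$, we can fix a positive multiple $d$ of $4$ such that
\begin{equation}
\label{eq:d}
  \sum_{j=0}^{d/2}\frac{(-2\pi^2)^j}{j!}<1.
\end{equation}
We embed $X$ into $\PP^N$ by composing any projective embedding with the Veronese embedding of degree $d$. Any $d$ distinct points of $X$ then impose independent conditions on linear forms, and hence also on quadratic forms.

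\begin{notation}
Let $\Gamma$ be the affine space of pairs $u=(h,g)$ consisting of a linear and a quadratic form on $\PP^N$. Let $Q_u\subset\PP^{N+1}$ be the quadric
\[
  y^2+hy+g=0.
\]
Forgetting $y$ defines a double cover $\pi\colon Q_u\to\PP^N$ with involution $y\mapsto-y-h$. We write $\cK_u$ for the anti-invariant part of $\pi_*\Ql$. This sheaf is zero on $\{h^2-4g=0\}$ and lisse of rank one on the complement. The sheaves $\cK_u$ are the fibres of a sheaf $\cK$ on $\PP^N\times\Gamma$ defined over $\F_p$.

For generic $u$, we put $D=\pi^{-1}(X)$, and we write $V_\ell$ for the anti-invariant part of the quadratic space $\IH^n(D,\cL_\ell)$.
\end{notation}

Let $Y\subset\PP^{N+1}$ be the projective cone over $X$. Then $D$ is a generic quadric section of $Y$, and a generic hyperplane section of $Y$ projects isomorphically onto $X$. Lemma~\ref{lem:quotient} gives
\begin{equation}
\label{eq:split}
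  \IH^n(D,\cL_\ell)\cong\bigl(\langle2\rangle\otimes\IH^n(X,\cL_\ell)\bigr)\perp V_\ell.
\end{equation}

\begin{proposition}
\label{prop:compare}
Let $r=\dim\IH^n(X,\cL_\ell)$. Then $\dim V_\ell\equiv r\pmod2$, and
\[
  \det V_\ell=\pm2^r\det\IH^n(X,\cL_\ell)
\]
with a sign that is independent of $\ell$. Moreover, there is a projective variety $X'$ of dimension $n-2$, independent of $\ell$, such that
\[
  \langle2\rangle\cdot w(X,\cL_\ell)=[V_\ell]+w(X',\cL_\ell)
\]
in $W(\Ql)$.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:even}, the space $\IH^n(D,\cL_\ell)$ is Witt equivalent to $R_\ell\perp R_\ell$, where $R_\ell$ is an orthogonal sum of intersection forms of linear sections of $Y$, taken with signs. Its dimension is therefore an even number $2e$, and its determinant is $(-1)^{e-\dim R_\ell}$. Both $e$ and $\dim R_\ell$ are independent of $\ell$ by Remark~\ref{rem:spread}. The first two assertions now follow from \eqref{eq:split}.

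Put $X'=Y\cap H_1\cap H_2\cap Q_u$. Proposition~\ref{prop:quadric} and \eqref{eq:split} give
\[
  \langle2\rangle\cdot w(X,\cL_\ell)+[V_\ell]=2w(X,\cL_\ell)-w(X',\cL_\ell).
\]
The last assertion follows because $\langle1\rangle+\langle1\rangle=\langle2\rangle+\langle2\rangle$.
\end{proof}

\begin{lemma}
\label{lem:vanishing}
For generic $u$, the group $H^i(X,\IC_X(\cL_\ell)\otimes\cK_u)$ equals $V_\ell$ if $i=0$ and vanishes otherwise.
\end{lemma}

\begin{proof}
The quadric $Q_u$ misses the vertex of $Y$, and the complement of the vertex is a line bundle over $X$. Lemma~\ref{lem:translate}~(1) thus gives $\IC_D(\cL_\ell)=\pi^*\IC_X(\cL_\ell)$. By the projection formula, the group in question is the anti-invariant part of $\IH^{n+i}(D,\cL_\ell)$. It is also the $i$-th compactly supported cohomology of a perverse sheaf on the affine variety $X\setminus\{h^2-4g=0\}$. It therefore vanishes for $i<0$ by Artin's theorem \cite[\S4.1]{BBD}, and for $i>0$ by Poincar\'e duality on $D$.
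\end{proof}

\subsection{Frobenius Traces}
Choose a model $\cX\subset\PP^N_S$ as in Definition~\ref{def:compatible}. We may assume that $S$ is smooth, that the fibres of $\cX$ are geometrically irreducible of dimension $n$, and that $\cX^\circ$ is smooth over $S$ and dense in each fibre. We may also assume that $S$ is a scheme over $\F_{p^2}$. Then half-integral Tate twists exist and preserve compatibility, so we can normalise the weight to be $a=-n$.

Let $P_\ell$ be as in Remark~\ref{rem:spread}, and let $\cV_\ell$ be the zeroth direct image of $P_\ell\otimes\cK$ under $\cX\times\Gamma\to S\times\Gamma$. By Lemma~\ref{lem:vanishing} and proper base change, there is a dense, open subset $U_\ell\subset S_\ell\times\Gamma$ on which $\cV_\ell$ is lisse and all other direct images vanish. The geometric generic stalk of $\cV_\ell$ is $V_\ell$. With our normalisation, the intersection form is invariant under the Galois group, so we get a representation
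\[
  \pi_1(U_\ell)\to\mathrm{O}(V_\ell).
\]
The sheaf $\cV_\ell$ has weights at most zero by \cite{Weil2} and the purity of intersection complexes \cite[\S5.3]{BBD}. As it is self-dual, it is pure of weight zero on $U_\ell$.

Let $s\in S_\ell(\F_q)$. For $x\in\cX_s(\F_q)$, let $\tau(x)$ be the trace of Frobenius on the stalk of $P_\ell$ at $x$. For $u=(h,g)\in\Gamma(\F_q)$, put
\[
  e_x(u)=\#\{y\in\F_q\mid y^2+h(x)y+g(x)=0\}-1
  \quad\text{and}\quad
  T(u)=\sum_{x\in\cX_s(\F_q)}\tau(x)e_x(u).
\]
By the trace formula, $T(u)$ is the trace of Frobenius on $\cV_\ell$ whenever $(s,u)\in U_\ell(\F_q)$. By Theorem~\ref{thm:gabber}, it is rational, and it is the same for $\ell$ and $\ell'$ if $s$ lies in $S_\ell\cap S_{\ell'}$.

Since $\cL_\ell$ is absolutely irreducible, the pairing induces an isomorphism $H^{2n}_c(X^\circ,\cL_\ell\otimes\cL_\ell)\cong\Ql$. After shrinking $S_\ell$ and $U_\ell$, the same holds on each geometric fibre over $S_\ell$.

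\begin{lemma}
\label{lem:moments}
Fix a closed point $s$ of $S_\ell$ and let $\F_q$ run through the finite extensions of its residue field. Regard $T$ as a random variable on $\Gamma(\F_q)$ with the uniform measure. As $q\to\infty$,
\begin{enumerate}
\item the moment $\E[T^{2j}]$ tends to $(2j)!/(2^jj!)$ whenever $2j\le d$, and
\item the probability that $T$ is an integer does not tend to $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\cX^\circ_s$ we have $\tau(x)=O(q^{-n/2})$. The trace formula for $\cL_\ell\otimes\cL_\ell$ and Deligne's bounds show that the sum of $\tau(x)^2$ over $\cX_s^\circ(\F_q)$ is $1+O(q^{-1/2})$. Stratify the complement so that the cohomology sheaves of $P_\ell$ are lisse on the strata. On a stratum of dimension $c$, they are concentrated in degrees at most $-c-1$, and hence have weights at most $-c-1$. So $\tau(x)^2=O(q^{-c-1})$ there, while the stratum has $O(q^c)$ points. Altogether,
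\begin{equation}
\label{eq:tau}
  \sum_x\tau(x)^2\to1\quad\text{and}\quad\max_x|\tau(x)|\to0.
\end{equation}

Counting monic quadratic polynomials shows that $e_x$ is $0$ with probability $1/q$, and takes each of the values $\pm1$ with probability $(1-1/q)/2$. By the choice of the embedding, any $d$ of the variables $e_x$ are independent. Now expand $T^{2j}$ as a sum over $2j$-tuples of points. A tuple in which some point occurs an odd number of times contributes zero to $\E[T^{2j}]$. The tuples in which some point occurs at least four times contribute $O(\max_x\tau(x)^2)$ in total. By \eqref{eq:tau}, the contribution of the remaining tuples tends to the number of partitions of a set of $2j$ elements into pairs. This proves (1).

As $d$ is divisible by $4$, the Taylor polynomial of degree $d$ of the cosine is an upper bound for the cosine on $\mathbb R$. By (1) and \eqref{eq:d}, we get
\[
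  \limsup_{q\to\infty}\E[\cos(2\pi T)]\le\sum_{j=0}^{d/2}\frac{(-1)^j(2\pi)^{2j}}{2^jj!}<1,
\]
which implies (2).
\end{proof}

\subsection{Monodromy}

\begin{proposition}
\label{prop:monodromy}
The representation of $\pi_1(U_\ell)$ on $V_\ell$ is absolutely irreducible, and the Zariski closure of its image contains $\SO(V_\ell)$.
\end{proposition}

\begin{proof}
Choose a closed point $s\in S_\ell$ over which the fibre $U_{\ell,s}$ is non-empty. The proportion of $\Gamma(\F_q)$ that lies in $U_{\ell,s}$ tends to $1$. Put $V=V_\ell\otimes\overline\Q_\ell$, and let $G\subset\mathrm{O}(V)$ be the Zariski closure of the image of the geometric fundamental group of $U_{\ell,s}$. It is reductive by \cite[Th\'eor\`eme 3.4.1]{Weil2}.

The arithmetic fundamental group of $U_{\ell,s}$ has infinite image. Otherwise, $T(u)$ would be a rational sum of roots of unity, and so an integer, for all $u\in U_{\ell,s}(\F_q)$. This would contradict Lemma~\ref{lem:moments}~(2). In particular, $\dim V\ge2$.

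The trace formula and Deligne's bounds give
\[
  q^{-\dim\Gamma}\sum_{u\in U_{\ell,s}(\F_q)}T(u)^4=\Tr\bigl(\mathrm{Frob}_q\mid(V^{\otimes4})^G\bigr)+O(q^{-1/2}).
\]
The eigenvalues on the right have absolute value one, so the upper limit of the right-hand side is $\dim(V^{\otimes4})^G$. The left-hand side is at most $\E[T^4]$, which tends to $3$. Since $V$ is self-dual, we obtain
\[
  \dim\operatorname{End}_G(V\otimes V)\le3.
\]
Now $V\otimes V$ is the direct sum of three non-zero representations: the trivial one, the traceless symmetric square, and $\bigwedge^2V\cong\mathfrak{so}(V)$. These must be irreducible and pairwise non-isomorphic. It follows that $\dim(V\otimes V)^G=1$, so $V$ is irreducible. It also follows that the Lie algebra of $G$ is either zero or $\mathfrak{so}(V)$.

Suppose that $G$ is finite. Its centraliser in $\mathrm{O}(V)$ is $\{\pm1\}$, so its normaliser is finite too. But the normaliser contains the image of the arithmetic fundamental group, which is infinite. Hence $G\supset\SO(V)$.
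\end{proof}

So far the open subset $U_\ell$ depends on $\ell$. We use the following two results to remove this dependence and to control lattices.

\begin{theorem}[{Lafforgue \cite[Proposition VII.7]{Lafforgue}, Drinfeld \cite[Theorem 1.1]{Drinfeld}}]
\label{thm:companions}
Let $U$ be a connected, smooth variety over a finite field of characteristic $p$, and let $\ell_0\ne p$. Let $\cV$ be an irreducible lisse $\overline\Q_{\ell_0}$-sheaf on $U$ with determinant of finite order, whose Frobenius characteristic polynomials have rational coefficients. Then for each $\ell\ne p$ there is a lisse $\overline\Q_\ell$-sheaf on $U$ with the same characteristic polynomials.
\end{theorem}

\begin{theorem}[{B\"ockle--Gajda--Petersen \cite{BGP}, see also \cite[Appendix E]{Drinfeld2}}]
\label{thm:residual}
Let $U$ be as above. Let $(\cV_\ell)_{\ell\ne p}$ be absolutely irreducible lisse $\Ql$-sheaves on $U$, whose Frobenius characteristic polynomials have rational coefficients and are independent of $\ell$. Then the reduction of $\cV_\ell$ modulo $\ell$ is absolutely irreducible for almost all $\ell$.
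\end{theorem}

\begin{proposition}
\label{prop:V}
The family $(V_\ell)$ has the following properties.
\begin{enumerate}
\item If $\dim V_\ell$ is even, then it has rational determinant.
\item For almost all $\ell$, there is $c_\ell\in\Ql^\times$ such that $\langle c_\ell\rangle\otimes V_\ell$ is unimodular.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a prime $\ell_0\ne p$ and put $U=U_{\ell_0}$. The sheaf $\cV_{\ell_0}$ is absolutely irreducible, has rational Frobenius traces, and has determinant of order at most two. For each $\ell$, Theorem~\ref{thm:companions} provides a lisse $\overline\Q_\ell$-sheaf on $U$ with the same traces. On $U\cap U_\ell$, this sheaf has the same traces as the irreducible sheaf $\cV_\ell\otimes\overline\Q_\ell$, so the two are isomorphic there by Chebotarev's theorem. Hence the Galois action on $V_\ell$ factors through $\pi_1(U)$ for every $\ell$. The resulting representations $\pi_1(U)\to\mathrm{O}(V_\ell)$ are absolutely irreducible, and their characteristic polynomials at all closed points of $U$ are rational and independent of $\ell$.

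Assume that $\dim V_\ell$ is even. Then the function $F\mapsto\det(F-F^{-1})$ is not identically zero on $\SO(V_{\ell_0})$. By Proposition~\ref{prop:monodromy}, it is non-zero on a non-empty, open subset of $\pi_1(U)$. By Chebotarev's theorem, this subset contains a Frobenius element $F$ of a closed point. The number $\det(F-F^{-1}\mid V_\ell)$ only depends on the characteristic polynomial of $F$. It is thus a non-zero rational number that is independent of $\ell$, and it represents $\det V_\ell$ by Lemma~\ref{lem:isometry}. This proves (1).

Let $\Lambda\subset V_\ell$ be a lattice that is stable under $\pi_1(U)$. Its dual lattice $\Lambda^\vee$ is stable as well. For almost all $\ell$, the representation $\Lambda/\ell\Lambda$ is irreducible by Theorem~\ref{thm:residual}, and then any two stable lattices are homothetic. Writing $\Lambda^\vee=c_\ell\Lambda$ proves (2).
\end{proof}

\section{Independence of $\ell$}
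\label{sec:independence}

\begin{theorem}
\label{thm:det}
Let $X$ be an irreducible, projective variety of dimension $n\ge1$ over $k$. Let $(\cL_\ell)$ be a compatible family of absolutely irreducible coefficient systems of sign $(-1)^n$ on $X$. If $\dim\IH^n(X,\cL_\ell)$ is even, then $(\IH^n(X,\cL_\ell))_{\ell\ne p}$ has rational determinant.
\end{theorem}

\begin{proof}
The space $V_\ell$ has even dimension by Proposition~\ref{prop:compare}, so $(V_\ell)$ has rational determinant by Proposition~\ref{prop:V}~(1). The determinant formula of Proposition~\ref{prop:compare} gives the claim.
\end{proof}

For constant coefficients, blowing up a point changes the parity of the dimension. We use the even case to control the determinant and the odd case to control lattices.

\begin{theorem}
\label{thm:main}
Let $X$ be a projective variety of even dimension $n$ over $k$. Then the family $(\IH^n(X,\Ql))_{\ell\ne p}$ is defined over $\Q$.
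\end{theorem}

\begin{proof}
We argue by induction on $n$, for all algebraically closed fields of characteristic $p$ at once. The intersection form is the orthogonal sum of those of the irreducible components, so we may assume that $X$ is irreducible. For $n=0$, the form is $\langle1\rangle$.

Let $n\ge2$ and let $\hat X$ be the blow-up of a smooth point. By Lemma~\ref{lem:point}, we have
\[
  \IH^n(\hat X,\Ql)\cong\IH^n(X,\Ql)\perp\langle-1\rangle.
\]
One of these two families has even dimension, and so has rational determinant by Theorem~\ref{thm:det}. Hence both have rational determinant.

Let $X_1\in\{X,\hat X\}$ be the variety for which the dimension is odd, and apply Section~\ref{sec:double} to $X_1$. By Proposition~\ref{prop:compare}, the family $(V_\ell)$ has odd dimension and rational determinant. In particular, $\det V_\ell$ has even valuation for almost all $\ell$. With $c_\ell$ as in Proposition~\ref{prop:V}~(2), the element $c_\ell^{\dim V_\ell}\det V_\ell$ also has even valuation. As $\dim V_\ell$ is odd, $c_\ell$ has even valuation. Thus $V_\ell$ is unimodular for almost all $\ell$.

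By Proposition~\ref{prop:compare}, we have
\[
  w(X_1)=\langle2\rangle\cdot\bigl([V_\ell]+w(X_1')\bigr)
\]
in $W(\Ql)$, where $X_1'$ is a projective variety of dimension $n-2$ that does not depend on $\ell$. By induction, the intersection form of $X_1'$ is defined over $\Q$, and hence unimodular for almost all $\ell$. So $\IH^n(X_1,\Ql)$ is unimodular for almost all $\ell$, and the same holds for $\IH^n(X,\Ql)$.

Finally, $\dim\IH^n(X,\Ql)$ is independent of $\ell$ by Remark~\ref{rem:spread}. For an ample line bundle $L$, the class $c_1(L)^{n/2}$ has self-intersection $\deg_LX\ne0$ for every $\ell$. The theorem now follows from Lemma~\ref{lem:descent}.
\end{proof}

\section{Lefschetz Forms, Quotients and Tate Classes}
\label{sec:applications}
Let $X$ be a projective variety of any dimension $n$ over $k$, let $L$ be an ample line bundle on $X$, and let $0\le2j\le n$. The \emph{Lefschetz form} on $\IH^{2j}(X,\Ql)$ is
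\[
  (x,y)\mapsto\int_Xc_1(L)^{n-2j}xy.
\]
It is non-degenerate by the hard Lefschetz theorem \cite[Th\'eor\`eme 5.4.10]{BBD}, which extends from finite fields to $k$ by Remark~\ref{rem:spread}.

\begin{corollary}
\label{cor:lefschetz}
The family $(\IH^{2j}(X,\Ql))_{\ell\ne p}$ with the Lefschetz forms is defined over $\Q$.
\end{corollary}

\begin{proof}
Replacing $L$ by a power multiplies the forms by a positive integer, so we may assume that $L$ is very ample. If $n\ge2j+2$, let $H$ be a generic hyperplane section of $X$. By Lemma~\ref{lem:translate}~(1) and Artin's theorem for $X\setminus H$, the restriction $\IH^{2j}(X)\to\IH^{2j}(H)$ is bijective. It preserves the Lefschetz forms by the projection formula. We may thus assume that $n=2j$ or $n=2j+1$. The first case is Theorem~\ref{thm:main}.

Let $n=2j+1$ and let $Y$ be the projective cone over $X$. The complement $Y'$ of the vertex is the total space of $L$. Consider the map
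\[
  \IH^{n-1}(X)\cong\IH^{n+1}_c(Y')\to\IH^{n+1}(Y)
\]
given by the Thom isomorphism. It is surjective because the stalk of $\IC_Y$ at the vertex is concentrated in negative degrees. The Thom class restricts to $c_1(L)$ on the zero section, so the intersection form of $Y$ pulls back to the Lefschetz form. As the latter is non-degenerate, the map is an isometry. Now apply Theorem~\ref{thm:main} to $Y$.
\end{proof}

\begin{corollary}
\label{cor:tate}
Assume that $k=\overline\F_p$, and choose a finite field over which $X$ and $L$ are defined. Let $T_\ell\subset\IH^{2j}(X,\Ql(j))$ be the space of generalised Tate classes, that is, the largest Frobenius-stable subspace on which all eigenvalues of Frobenius are roots of unity. Then the Lefschetz form is non-degenerate on $T_\ell$, and $(T_\ell)_{\ell\ne p}$ has rational determinant.
\end{corollary}

\begin{proof}
The Frobenius $F$ is an isometry of the Lefschetz form, and the set of roots of unity is closed under inversion. Hence $\IH^{2j}(X,\Ql(j))=T_\ell\perp T_\ell^\perp$, and no eigenvalue of $F$ on $T_\ell^\perp$ is a root of unity. The characteristic polynomial of $F$ on $T_\ell^\perp$ is obtained from the one on the whole space by removing the cyclotomic factors. By Theorem~\ref{thm:gabber}, it is rational and independent of $\ell$. So $(T_\ell^\perp)$ has rational determinant by Lemma~\ref{lem:isometry}, and the claim follows from Corollary~\ref{cor:lefschetz}.
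\end{proof}

\begin{corollary}
\label{cor:quotient}
Let a finite group $G$ act on a connected, smooth, projective variety $Y$ of even dimension $n$ over $k$. Then the family $(H^n(Y,\Ql)^G)_{\ell\ne p}$ with the cup product is defined over $\Q$.
\end{corollary}

\begin{proof}
We may assume that the action is faithful. Then it is free on a dense, open subset, and Lemma~\ref{lem:quotient} gives
\[
  H^n(Y,\Ql)^G\cong\langle|G|\rangle\otimes\IH^n(Y/G,\Ql).
\]
The quotient $Y/G$ is a projective variety, so Theorem~\ref{thm:main} applies to it.
\end{proof}

\bigskip
\noindent Keywords: intersection cohomology, independence of $\ell$, quadratic forms, monodromy\\
Mathematics Subject Classification: 14F20, 14G17, 11E81, 14D05
\end{document}
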